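\documentclass{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Cl}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Mr}{\operatorname{MR}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{On green fields and tori in positive characteristic}
\author{Claude}
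\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of the weak conjecture on intersections with tori which holds in positive characteristic. With it we construct, in every characteristic $p>0$, a field of Morley rank $\omega\cdot2$ with a definable torsion-free multiplicative subgroup of rank $\omega$, and we axiomatize its theory. The same method proves Masser's Zil'ber--Pink conjecture for curves in multiplicative groups of positive characteristic, together with its analogue in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Hrushovski \cite{Hr92} showed that an algebraically closed field can carry additional structure and still have finite Morley rank. His method was used by Poizat \cite{Po99} and by Baldwin and Holland \cite{BH00} to add a predicate of \emph{black} points, and Baudisch, Martin-Pizarro and Ziegler \cite{BMZ06} gave a streamlined account with explicit axioms. Behind these constructions lay the wish to take a subgroup as predicate. Fields with a proper infinite definable multiplicative subgroup, the \emph{bad} fields, are a basic obstacle in the study of groups of finite Morley rank. Poizat \cite{Po01} obtained two fields of rank $\omega\cdot 2$ with a subgroup of rank $\omega$: a \emph{red} additive subgroup in positive characteristic, and a \emph{green} torsion-free multiplicative subgroup in characteristic $0$. They were collapsed to finite rank in \cite{BMZ07} and \cite{BHMW09}.

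Green points in positive characteristic meet two obstacles. One concerns the collapse. By Wagner \cite{Wa01}, an infinite definable multiplicative subgroup of a field of finite Morley rank and positive characteristic always has torsion (see also \cite{Wa03}). The other arises already in infinite rank. Poizat's axioms rest on the weak conjecture on intersections with tori, or \emph{weak CIT} \cite{Po01,Zi02}, a consequence of Ax's theorem \cite{Ax71}. It provides, for a variety $V\subset\Gm^n$, finitely many proper subtori whose cosets contain every component of unexpectedly large dimension of an intersection of $V$ with a coset of a subtorus. This is false in characteristic $p$. The surface
\[x_1+x_2=1,\qquad x_3+x_4=1\]
meets the two-dimensional torus $x_3=x_1^q$, $x_4=x_2^q$ in a curve for every power $q$ of $p$, and a given non-trivial character is constant on at most one of these curves. As far as we know, no substitute for the weak CIT was available, and the existence of green fields in positive characteristic has remained open.

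We remove the second obstacle. Throughout, $p$ is a prime, all fields have characteristic $p$, and $k_0$ is the algebraic closure of $\Fp$.

\begin{mainthm}
There is an algebraically closed field $K$ of characteristic $p$ with a divisible torsion-free subgroup $G$ of $K^*$ such that $(K,G)$ has Morley rank $\omega\cdot 2$ and $G$ has Morley rank $\omega$.
\end{mainthm}

By Wagner's theorem the ranks cannot be made finite. We do not decide whether bad fields of finite rank, necessarily with torsion, exist in characteristic $p$.

In the example above, every \emph{point} of the offending curves lies on a line $\{x_1=c_1,\ x_2=c_2\}$ of the surface, and this line is just as atypical as the curve. This turns out to be the general situation. We write $\dim_y$ for the local dimension at $y$.

\begin{theorem}[Pointwise weak CIT]\label{T:cit}
Let $(V_b)$ be a constructible family, defined over $\Fp$, of closed subvarieties of $\Gm^n$. There is a finite set $\HH$ of subtori with the following property. For all $b$ and $y\in V_b$, over any algebraically closed field, and every subtorus $H$, there is $H'\in\HH$ with
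\begin{align*}
\dim_y(V_b\cap yH')&\geq\dim_y(V_b\cap yH),\\
\dim H'-\dim_y(V_b\cap yH')&\leq\dim H-\dim_y(V_b\cap yH).
\end{align*}
\end{theorem}

In particular, the openness theorem of Bombieri, Masser and Zannier \cite{BoMZ07} holds in positive characteristic (Corollary \ref{C:open}). The method also gives a statement of Zil'ber--Pink type.

\begin{theorem}\label{T:masser}
Let $V\subset\Gm^n$ be an irreducible variety of dimension $d$ over an algebraically closed field $K$. Assume that, for all linearly independent $\lambda_0,\dotsc,\lambda_d\in\Z^n$, the functions $x^{\lambda_0},\dotsc,x^{\lambda_d}$ on $V$ are algebraically independent over $\Fp$. Then the points of $V(K)$ which lie in an algebraic subgroup of codimension greater than $d$ are not Zariski dense in $V$.
\end{theorem}

For $d=1$ the conclusion is finiteness. This was conjectured by Masser \cite{Ma14}, who proved it for $n=3$ and for certain lines.

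Both theorems come from passing to an ultraproduct, where multiplicative relations of unbounded size converge to relations with $p$-adic exponents. Such relations obey an inequality of Ax--Schanuel type. Inequalities of this kind in positive characteristic, including the case of $p$-adic powers, are due to Kowalski \cite{Ko19}. We give a short direct proof of the form we need, modelled on Ax's argument. Working over the infinitely $p$-divisible part of a separably closed field is an idea from Hrushovski's proof of the Mordell--Lang conjecture \cite{Hr96}. Once Theorem \ref{T:cit} is at hand, the amalgamation follows the plan of \cite{Po01} and \cite{BMZ06}.

Section \ref{S:exp} contains the inequality and its consequence for ultraproducts. Theorems \ref{T:cit} and \ref{T:masser} are proved in Section \ref{S:tori}. We then introduce the predimension, construct rich fields, and show that they have a complete theory whose $\aleph_1$-saturated models are rich. The ranks are determined in the last section.

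\section{$p$-adic exponents}\label{S:exp}

Let $A$ be an algebraically closed field and $x$ an $n$-tuple of non-zero elements of some extension. We write $\td(x/A)$ for the transcendence degree, and put
\[\Lambda(x/A)=\{\lambda\in\Z^n\mid x^\lambda\in A\},\qquad \rk(x/A)=n-\rank\Lambda(x/A).\]
The quotient $\Z^n/\Lambda(x/A)$ is torsion-free. The locus of $x$ over $A$ lies in a coset of a subtorus of dimension $\rk(x/A)$, and in no smaller one. For a subgroup $\Lambda$ of $\Z^n$, we denote by $x^\Lambda$ the tuple of monomials given by a basis of $\Lambda$.

If $F$ is finitely generated over $A$, then $F^*/A^*$ embeds in the divisor group of a normal projective model, so it is free abelian. Call a tuple $y$ in $F^*$ \emph{primitive} if its classes form a basis of a subgroup of $F^*/A^*$ with torsion-free quotient. Every finitely generated subgroup of $F^*/A^*$ has finite index in a subgroup generated by a primitive tuple.

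\begin{lemma}\label{L:dlog}
If $y$ is primitive, the forms $dy_i/y_i\in\Omega_{F/A}$ are linearly independent over $A$.
\end{lemma}
\begin{proof}
Take a non-trivial relation $\sum c_i\,dy_i/y_i=0$ of minimal support, with one coefficient equal to $1$. The Cartier operator yields $\sum c_i^{1/p}\,dy_i/y_i=0$, so all $c_i$ lie in $\Fp$ by minimality. Lift them to $\lambda\in\Z^n$. Then $d(y^\lambda)=0$, that is, $y^\lambda\in F^p$. Since $y$ is primitive, $p$ divides $\lambda$, a contradiction.
\end{proof}

Now let $L$ be a separably closed field. Then $C=\bigcap_jL^{p^j}$ is algebraically closed. For $x\in(L^*)^n$, let $N(x)$ be the set of all $\nu\in\Z_p^n$ such that, for every $j$,
\[x^\lambda\in L^{p^j}\quad\text{whenever $\lambda\in\Z^n$ and $\lambda\equiv\nu\bmod p^j$.}\]
This is a $\Z_p$-module containing $\Lambda(x/C)$. If $p\nu\in N(x)$, then $\nu\in N(x)$. Hence a basis of $N(x)$ remains linearly independent modulo $p$.

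\begin{theorem}\label{T:ax}
If $e$ of the coordinates of $x$ are $p$-independent in $L$, then
\[\td(x/C)\geq e+\rank N(x)-\rank\Lambda(x/C).\]
\end{theorem}
\begin{proof}
Put $F=C(x)$ and $d=\td(x/C)$. Choose a primitive $n'$-tuple $y$ whose classes generate a finite extension of the group generated by $x$ in $F^*/C^*$. Writing $x$ in terms of $y$ gives a map $\Z_p^n\to\Z_p^{n'}$ with kernel $\Lambda(x/C)\otimes\Z_p$ which sends $N(x)$ into $N(y)$. So it suffices to prove $d\geq e+b$, where $b=\rank N(y)$.

Let $\nu_1,\dotsc,\nu_b$ be a basis of $N(y)$. Put $u_{i,j}=y^{\lambda}$ for some integer vector $\lambda\equiv\nu_i\bmod p^j$. This element is well defined up to a factor in $(F^*)^{p^j}$. The fields
\[E_j=F^{p^j}(u_{1,j},\dotsc,u_{b,j})\]
form a decreasing chain, and $E_j\subset L^{p^j}$. The $e$ elements which are $p$-independent in $L$ generate an extension of degree $p^{je}$ of $L^{p^j}$, so $[F:E_j]\geq p^{je}$. As $[F:F^{p^j}]=p^{jd}$, we get
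\begin{equation}\label{E:upper}
[E_j:F^{p^j}]\leq p^{j(d-e)}.
\end{equation}

For $j\geq1$, let $\Omega_j$ be the $E_j$-vector space of differentials of $E_j$ over $F^{p^j}$. It is spanned by the forms $\omega_{i,j}=du_{i,j}/u_{i,j}$. Since $E_j^pF^{p^j}=E_{j-1}^p$, we have $[E_j:E_{j-1}^p]=p^{\dim\Omega_j}$. Therefore
\begin{equation}\label{E:growth}
[E_j:F^{p^j}]=p^{\dim\Omega_j}\cdot[E_{j-1}:F^{p^{j-1}}].
\end{equation}

We claim that $\dim\Omega_j=b$ for all large $j$. Let $R_j\subset F^b$ be the $F$-span of all $c\in E_j^b$ with $\sum_ic_i\omega_{i,j}=0$. Its dimension is $b-\dim\Omega_j$. The natural map $\Omega_{j+1}\to\Omega_j$ sends $\omega_{i,j+1}$ to $\omega_{i,j}$, so $R_{j+1}\subset R_j$. Thus $R_j$ equals a fixed space $R$ for all large $j$. The reduced echelon basis of $R$ has its entries in $E_j$ for all these $j$, hence in $C$.

If $R\neq0$, there is therefore a non-zero $c\in R\cap C^b$. Applying the natural map $\Omega_j\to\Omega_{F/C}$, we obtain
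\[\sum_{k=1}^{n'}\Bigl(\sum_{i=1}^bc_i\bar\nu_{i,k}\Bigr)\frac{dy_k}{y_k}=0,\]
where $\bar\nu_i$ is the reduction of $\nu_i$ modulo $p$. The $\bar\nu_i$ are linearly independent, so this contradicts Lemma \ref{L:dlog}. The claim follows.

By (\ref{E:growth}), there is $j_0$ with $[E_j:F^{p^j}]\geq p^{b(j-j_0)}$ for all $j$. Comparing with (\ref{E:upper}) gives $b\leq d-e$.
\end{proof}

In the sequel we use this theorem only through the next lemma.

\begin{lemma}\label{L:limit}
Let $A_i\subset K_i$ be algebraically closed fields and $a_i\in(K_i^*)^n$, for $i$ in some index set. Let $A\subset K$ and $a$ be their ultraproducts with respect to an ultrafilter. Suppose that $\td(a_i/A_i)=e$ and $\rk(a_i/A_i)=m$ for almost all $i$. Then there is an algebraically closed field $C$ between $A$ and $K$ such that
\[\td(a/C)\geq e+\max\{0,\ \rk(a/C)-m\}.\]
\end{lemma}
\begin{proof}
Let $L_i$ be the separable closure of $A_i(a_i)$ in $K_i$, let $L$ be the ultraproduct of the $L_i$, and put $C=\bigcap_jL^{p^j}$. Since $A$ is perfect, $A\subset C$. The tuple $a_i$ contains a separating transcendence basis of $L_i$ over $A_i$, which is a $p$-basis of $L_i$. Hence $e$ of the coordinates of $a$ are $p$-independent in $L$.

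Choose a basis of each $\Lambda(a_i/A_i)$. It consists of $n-m$ vectors which are independent modulo $p$. Their limits in the compact space $\Z_p^n$ are again independent modulo $p$. These limits belong to $N(a)$. Indeed, if $\lambda$ is congruent modulo $p^j$ to such a limit, then $a_i^\lambda\in A_i^*\cdot(L_i^*)^{p^j}\subset L_i^{p^j}$ for almost all $i$. Thus $\rank N(a)$ is at least $n-m$, and it is also at least $\rank\Lambda(a/C)=n-\rk(a/C)$. Now apply Theorem \ref{T:ax}.
\end{proof}

\section{Tori}\label{S:tori}

For a closed $V\subset\Gm^n$ and a subtorus $H$, the function $y\mapsto\dim_y(V\cap yH)$ is the local fibre dimension of $V\to\Gm^n/H$. It is upper semicontinuous on $V$, and constructible in families. We denote the image of $V$ in $\Gm^n/H$ by $V/H$.

\begin{proof}[Proof of Theorem \ref{T:cit}]
List all subtori as $H_1,H_2,\dotsc$ If the theorem fails, then for every $i$ there are $b_i$ and $y_i\in V_{b_i}$ over an algebraically closed field $A_i$, and a subtorus $T_i$, for which none of $H_1,\dotsc,H_i$ can serve as $H'$. Let $W_i$ be a component of $V_{b_i}\cap y_iT_i$ through $y_i$ of maximal dimension, and let $a_i$ be generic in $W_i$ over $A_i$. Fix a non-principal ultrafilter. For almost all $i$, the numbers $e=\dim W_i$ and $m=\rk(a_i/A_i)$ are constant, and $m\leq\dim T_i$.

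Take $C$ as in Lemma \ref{L:limit}, and put $f=\td(a/C)$. The limit $b$ of the $b_i$ lies in $C$. So the locus of $a$ over $C$ is contained in $V_b\cap aH'$ for a subtorus $H'$ of dimension $\rk(a/C)$. Thus $\dim_a(V_b\cap aH')\geq f$. By \L o\'s's theorem the same holds for $a_i$ and $b_i$, for almost all $i$. By semicontinuity it then holds at every point of $W_i$, in particular at $y_i$. Lemma \ref{L:limit} says that
\[f\geq e\quad\text{and}\quad\dim H'-f\leq m-e\leq\dim T_i-e.\]
Hence $H'$ serves for almost all $i$, a contradiction.
\end{proof}

Following \cite{BoMZ07}, call a point $y$ of an irreducible variety $V\subset\Gm^n$ \emph{anomalous} if $\dim_y(V\cap yH)>\max\{0,\dim V+\dim H-n\}$ for some subtorus $H$. Call $V$ \emph{non-degenerate} if $\dim V/H=\min\{\dim V,n-\dim H\}$ for all $H$.

\begin{corollary}\label{C:open}
The anomalous points of $V$ form a closed subset. It is proper if and only if $V$ is non-degenerate.
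\end{corollary}
\begin{proof}
By Theorem \ref{T:cit}, only finitely many $H$ need be considered. Each $H$ contributes a closed subset, which is all of $V$ exactly when $\dim V/H<\min\{\dim V,n-\dim H\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:masser}]
Suppose that the set $\{a_i\}_{i\in I}$ of these points is dense, so in particular $n>d$. Choose an ultrafilter on $I$ which concentrates on every non-empty open subset of $V$. The limit $a$ is then generic in $V$ over $K$. For almost all $i$, the numbers $e=\td(a_i/k_0)$ and $m=\rk(a_i/k_0)$ are constant, and $m\leq n-d-1$.

Let $V$ be defined over $k_0(t)$, for a finite tuple $t$ in $K$. An algebraic dependence passes from the ultraproduct to almost all factors, so $\td(t/k_0(a_i))\leq\td(t/k_0(a))$ for almost all $i$. Hence $\td(t/k_0)\leq e+\td(t/k_0(a))$. Since
\[\td(t/k_0)+d=\td(a,t/k_0)=\td(a/k_0)+\td(t/k_0(a)),\]
we obtain $\td(a/k_0)\leq e+d$.

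Now apply Lemma \ref{L:limit} with $A_i=k_0$. Put $\Lambda=\Lambda(a/C)$ and $s=\rank\Lambda$. Then $\rk(a/C)-m\geq d+1-s$, so
\[\td(a/C)\geq e+\max\{0,d+1-s\}.\]
The tuple $a^\Lambda$ lies in $C$, and $\td(a^\Lambda/k_0)\geq\min\{s,d+1\}$ by the hypothesis on $V$. Therefore
\[\td(a/k_0)\geq\td(a/C)+\td(a^\Lambda/k_0)\geq e+d+1,\]
a contradiction.
\end{proof}

\begin{remark}
For non-degenerate $V$, the hypothesis of Theorem \ref{T:masser} is also necessary. If it fails, some $d+1$ independent monomials map $V$ dominantly to a hypersurface of $\Gm^{d+1}$ defined over $k_0$. The $k_0$-points of this hypersurface are dense and are torsion points. Their preimages are dense in $V$ and lie in subgroups of codimension $d+1$.
\end{remark}

\section{Green points}\label{S:green}

A \emph{green field} is a pair $M=(K,G)$, where $K$ is algebraically closed and $G$ is a divisible torsion-free subgroup of $K^*$. The elements of $G$ are called \emph{green}, and they form a $\Q$-vector space. From now on, \emph{subfield} means algebraically closed subfield. A subfield $A$ is itself a green field, with green group $G(A)=G\cap A$. Note that $G(k_0)=1$. We call $A$ \emph{small} if it has finite transcendence degree, and write $A\gen{x}$ for the algebraic closure of $A(x)$.

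For a tuple $x$ of non-zero elements put
\[\delta(x/A)=2\td(x/A)-\rk(x/A).\]
If $x$ is green, $\rk(x/A)$ is its linear dimension over $G(A)$. Let $A\subset C$ and $y=x^{\Lambda(x/C)}$. Then $\rk(x/A)=\rk(x/C)+\rk(y/A)$ and $\td(x/A)\geq\td(x/C)+\td(y/A)$, so
\begin{equation}\label{E:split}
\delta(x/A)\geq\delta(x/C)+\delta(y/A).
\end{equation}

\begin{definition}
A subfield $A$ is \emph{self-sufficient} in $M$, written $A\leq M$, if $\delta(x/A)\geq0$ for all green tuples $x$ in $M$. The class $\Cl$ consists of the green fields $M$ with $k_0\leq M$.
\end{definition}

By (\ref{E:split}), the relation $\leq$ is transitive. The next lemma is the first place where the characteristic matters.

\begin{lemma}\label{L:ultra}
If $A_i\leq M_i$ for all $i$, then $A\leq M$ for the ultraproducts. The class $\Cl$ is elementary.
\end{lemma}
\begin{proof}
We show $\delta(x/A)\geq0$ by induction on the length of the green tuple $x$. Represent $x$ by green tuples $x_i$, with $\td(x_i/A_i)=e$ and $\rk(x_i/A_i)=m\leq2e$ for almost all $i$. If $e=0$, then $x$ lies in $A$. Otherwise take $C$ as in Lemma \ref{L:limit}. We have
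\[\delta(x/C)\geq\td(x/C)+e-m\geq2e-m\geq0.\]
Since $\td(x/C)>0$, the green tuple $y=x^{\Lambda(x/C)}$ is shorter than $x$. So $\delta(y/A)\geq0$ by induction, and (\ref{E:split}) gives $\delta(x/A)\geq0$.

If all $A_i$ equal $k_0$, then $G(A)=1$, so $k_0\leq A\leq M$. Thus $\Cl$ is closed under ultraproducts. It is also closed under isomorphisms and elementary substructures, hence elementary.
\end{proof}

Let $M\in\Cl$. For small subfields $A\subset B$ define
\[\delta(A)=2\td(A/k_0)-\dim_\Q G(A)\geq0,\qquad\delta(B/A)=\delta(B)-\delta(A).\]
If $x$ is a basis of $G(B)$ over $G(A)$, then
\begin{equation}\label{E:basis}
\delta(B/A)=\delta(x/A)+2\td(B/A\gen{x}).
\end{equation}
For any green tuple $x$ we have $\delta(A\gen{x}/A)\leq\delta(x/A)$, with equality exactly when $x$ spans $G(A\gen{x})$ over $G(A)$. It follows that a small $A$ is self-sufficient if and only if $\delta(B)\geq\delta(A)$ for all small $B\supset A$.

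Among the small subfields containing a given set $S$ of finite transcendence degree, those with the least value of $\delta$ are therefore self-sufficient. Let $\cl(S)$ be one of them of least transcendence degree. The function $\delta$ is submodular:
\[\delta(B\gen{D})+\delta(B\cap D)\leq\delta(B)+\delta(D).\]
So if $D\leq M$ is small and contains $S$, then $\delta(\cl(S)\cap D)\leq\delta(\cl(S))$, whence $\cl(S)\subset D$. Thus $\cl(S)$ is the smallest self-sufficient subfield of finite transcendence degree containing $S$.

A proper extension $A\leq B$ of small fields in $\Cl$ is \emph{minimal} if no subfield strictly between them is self-sufficient in $B$. Every self-sufficient extension of small fields is a finite tower of minimal ones.

\begin{lemma}\label{L:minimal}
A minimal extension $A\leq B$ is of one of the following types.
\begin{enumerate}[\upshape(1)]
\item $\delta(B/A)=0$, and $B=A\gen{x}$ for any basis $x$ of $G(B)$ over $G(A)$.
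\item $B=A\gen{g}$, where $g\notin A$ is green and spans $G(B)$ over $G(A)$.
\item $B=A\gen{w}$ for a single element $w$, and $G(B)=G(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $G(B)=G(A)$, every intermediate subfield is self-sufficient, and we are in case (3). Otherwise take a green $g\in B\setminus A$. The closure of $Ag$ in $B$ is $B$, so $\delta(B/A)\leq\delta(A\gen{g}/A)\leq1$. If $\delta(B/A)=1$, then $A\gen{g}$ is self-sufficient and we are in case (2). If $\delta(B/A)=0$, use (\ref{E:basis}).
\end{proof}

\begin{definition}
An irreducible closed $V\subset\Gm^n$ is \emph{rotund} if $2\dim V/H\geq n-\dim H$ for all subtori $H$. We put $\delta(V)=2\dim V-n$.
\end{definition}

If $x$ is generic in $V$ over $A$, rotundity means that $2\td(x^\Lambda/A)\geq\rank\Lambda$ for all subgroups $\Lambda$ of $\Z^n$. In particular, if $A\leq M$ and $x$ is green and linearly independent over $G(A)$, then the locus $V$ of $x$ over $A$ is rotund and $\delta(V)=\delta(x/A)$.

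\begin{lemma}\label{L:rotund}\mbox{}
\begin{enumerate}[\upshape(1)]
\item Rotundity is a definable property in constructible families.
\item If $V$ is rotund and defined over $A$, there is a non-empty open $O\subset V$, defined over $A$, such that $\delta(x/A')\leq\delta(V)$ for all $x\in O$ and all algebraically closed $A'\supset A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be an irreducible member of a family, and take $\HH$ from Theorem \ref{T:cit}. Write $f_H=\dim V-\dim V/H$ for the generic fibre dimension. The rotundity condition for $H$ reads $2f_H-\dim H\leq\delta(V)$. Let $O$ be the open set of all $y\in V$ with $\dim_y(V\cap yH')=f_{H'}$ for every $H'\in\HH$. For $y\in O$ and any $H$, the two inequalities of Theorem \ref{T:cit} give an $H'\in\HH$ with
\begin{equation}\label{E:test}
2\dim_y(V\cap yH)-\dim H\leq2f_{H'}-\dim H'.
\end{equation}
Since $\dim_y(V\cap yH)\geq f_H$, it suffices to test rotundity on $\HH$. This proves (1).

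For (2), the locus of $x$ over $A'$ lies in $V\cap xH$ for some $H$ of dimension $\rk(x/A')$. So $\delta(x/A')$ is at most the left side of (\ref{E:test}) at $y=x$, and the right side is at most $\delta(V)$.
\end{proof}

We also need to control the green roots of a tuple. The following is the usual argument from Kummer theory (compare \cite{Hi12}).

\begin{lemma}\label{L:kummer}
Let $A\subset B$ be small fields in $\Cl$. There is a basis $x$ of $G(B)$ over $G(A)$ whose locus $V$ over $A$ has the following property. Suppose that $x'$ and $x''$ are green points of $V$ in two green fields extending a green field $A'\supset A$, both generic over $A'$. Then some field isomorphism $A'\gen{x'}\to A'\gen{x''}$ over $A'$ sends the green $k$-th root of $x'$ to that of $x''$, for all $k$.
\end{lemma}
\begin{proof}
Take any basis $z$, and put $F=A(z)$. An element of $F^*$ with a power in $A^*z^{\Z^n}$ is the product of an element of $A^*$ and a green element of the $\Q$-span of $z$. So there is a green basis $x$ which is primitive in $F$, with $F=A(x)$.

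For $k$ prime to $p$, the tuple $x$ generates a subgroup of order $k^n$ in $F^*/(F^*)^k$. By Kummer theory, the preimage of $V$ under the $k$-th power map is irreducible. As the $p$-th power map is bijective, this holds for all $k$. The $k$-th roots of $x'$ and $x''$ are generic in this preimage, so they have the same field type over $A'$.
\end{proof}

The conclusion of the lemma clearly holds for $V=\Gm$ as well.

\section{Rich fields}\label{S:rich}

\begin{lemma}\label{L:amalgam}
The class $\Cl$ has the amalgamation property for self-sufficient embeddings.
\end{lemma}
\begin{proof}
Let $A\leq M$ and $A\leq B$. Place $M$ and $B$ algebraically independently over $A$, and let $M'$ be the algebraic closure of their compositum, with green group $G(M)G(B)$. If $g\in G(B)$, $h\in G(M)$ and $gh\in M$, then $g\in B\cap M=A$, so $gh\in G(M)$. Hence the new group meets $M$ in $G(M)$, and in particular it is torsion-free.

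A green tuple $x$ of $M'$ is a coordinatewise product of a green tuple $g$ of $B$ and one of $M$. Thus $\delta(x/M)=\delta(g/M)=\delta(g/A)\geq0$. So $M\leq M'$, and $M'\in\Cl$ by transitivity. By symmetry, $B\leq M'$.
\end{proof}

A field $M\in\Cl$ is \emph{rich} if, whenever $A\leq M$ and $A\leq B$ with $B\in\Cl$ small, there is an embedding of $B$ over $A$ onto a self-sufficient subfield of $M$. By Lemma \ref{L:amalgam} and a union of chains, rich fields exist.

\begin{corollary}\label{C:backforth}
Every isomorphism between small self-sufficient subfields of two rich fields is an elementary map. Any two rich fields are elementarily equivalent.
\end{corollary}
\begin{proof}
Taking closures and using richness, we see that these isomorphisms form a back-and-forth system. It contains the identity of $k_0$.
\end{proof}

\section{A theory for $\Cl$}\label{S:theory}

Let $T$ be the theory, in the ring language with a predicate for $G$, with the following axioms.
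\begin{enumerate}[(I)]
\item The structure belongs to $\Cl$.
\item The green points are Zariski dense in every rotund variety $V$ with $\delta(V)=0$.
\end{enumerate}
These are first-order schemes, by Lemmas \ref{L:ultra} and \ref{L:rotund}.

\begin{theorem}\label{T:rich}
Every rich field is a model of $T$, and every $\aleph_1$-saturated model of $T$ is rich. In particular, $T$ is complete.
\end{theorem}
\begin{proof}
Let $M$ be rich. Suppose that a rotund variety $V\subset\Gm^n$ and a proper closed subset of it are defined over a small $A\leq M$. Let $x$ be generic in $V$ over $A$. By rotundity, $x$ is multiplicatively independent over $A$. Choose a compatible system of roots of $x$, and give $B=A\gen{x}$ the green group $G(A)x^{\Q^n}$. Rotundity says that $A\leq B$. An embedding of $B$ into $M$ over $A$ yields a green point of $V$ outside the closed subset. So Axiom (II) holds.

Now let $M$ be an $\aleph_1$-saturated model of $T$. We first note:
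\begin{quote}
$(*)$ If $A\leq M$ is small and $V$ is rotund over $A$ with $\delta(V)=0$, then $M$ contains a green point $x$ of $V$ generic over $A$. Moreover $A\gen{x}\leq M$, and $x$ spans $G(A\gen{x})$ over $G(A)$.
\end{quote}
The point exists by Axiom (II) and saturation. The rest follows from $0\leq\delta(A\gen{x}/A)\leq\delta(x/A)=0$.

Let $A\leq M$ be small and $A\leq B$ minimal. We have to embed $B$, and we follow the cases of Lemma \ref{L:minimal}.

\medskip
\noindent Case 1. Choose a basis as in Lemma \ref{L:kummer}, and apply $(*)$ to its locus.

\medskip
\noindent Case 2. It is enough to find a green $g\in M$ with $\delta(\cl(Ag)/A)=1$. Indeed, then $\cl(Ag)=A\gen{g}$, its green group is spanned by $g$ over $G(A)$, and it is isomorphic to $B$ over $A$.

Suppose that there is no such element, so that $\delta(\cl(Ag)/A)=0$ for every green $g$. By (\ref{E:basis}), $\cl(Ag)=A\gen{x}$ for a green basis $x$, whose locus $V$ is rotund with $\delta(V)=0$. Take $O\subset V$ as in Lemma \ref{L:rotund}. Then $g$ satisfies a formula over $A$ which implies that it is algebraic over $A(x')$ for some green $x'\in O$. By saturation, finitely many of these formulas cover $G$. Let $n_0$ bound the dimensions of the corresponding varieties.

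Let $A'\leq M$ be any small subfield containing $A$, and let $g$ be green. Then $g\in A'\gen{x'}$ for a green tuple $x'$ with $\td(x'/A')\leq n_0$ and $\delta(x'/A')\leq0$. Thus $A'\gen{x'}$ is self-sufficient, and
\begin{equation}\label{E:bound}
\td(\cl(A'g)/A')\leq n_0.
\end{equation}

Fix $n>n_0$. Choose elements $c_{ij}\in M$, for $1\leq i\leq n$ and $0\leq j\leq n$, which are algebraically independent over $k_0$. Let $A'=\cl(Ac)$, and define $V\subset\Gm^{2n}$ by
\[x_{n+i}=c_{i0}+\sum_{j=1}^nc_{ij}x_j\qquad(1\leq i\leq n).\]
Let $x$ be generic in $V$ over $A'$. The tangent space of $V$ at $x$, translated to the identity, is the graph of the matrix $(c_{ij}x_j/x_{n+i})_{i,j\geq1}$, whose entries are algebraically independent over $k_0$. So it is in general position with respect to the Lie algebra of every subtorus. It follows that
\[\td(x^\Lambda/A')=\min\{n,\rank\Lambda\}\quad\text{for all subgroups $\Lambda$ of $\Z^{2n}$.}\]
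Hence $V$ is rotund with $\delta(V)=0$, and by $(*)$ we may take $x$ green in $M$.

The field $D=\cl(A'x_1)$ is contained in $A'\gen{x}$, and $\delta(D/A')=0$. Its green group is spanned over $G(A')$ by some $x^\Lambda$, with $r=\rank\Lambda\geq1$. Then $r=2\td(D/A')\geq2\min\{n,r\}$. This forces $r=2n$ and $\td(D/A')=n$, contradicting (\ref{E:bound}).

\medskip
\noindent Case 3. Applying Case 2 twice, we find $B'=A\gen{g_1,g_2}\leq M$, where $g_1,g_2$ are algebraically independent over $A$ and span $G(B')$ over $G(A)$. Put $w=g_1+g_2$. The elements $g_1$ and $g_2=w-g_1$ are multiplicatively independent over $A\gen{w}$, so $G(A\gen{w})=G(A)$. A green tuple of $B'$ not contained in $A\gen{w}$ has transcendence degree $1$ and linear dimension at most $2$ over it. Hence $A\gen{w}\leq B'\leq M$, and $A\gen{w}$ is isomorphic to $B$ over $A$.

\medskip
Thus $M$ is rich. Completeness follows from Corollary \ref{C:backforth}.
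\end{proof}

\section{Ranks}\label{S:ranks}

We work in an $\aleph_1$-saturated model $M=(K,G)$ of $T$, and denote Morley rank by $\Mr$ and Lascar rank by $\U$. Upper bounds will come from the following observation. If a formula over $A$ belongs to at most one type of Morley rank $\geq\alpha$ over each small self-sufficient $A'\supset A$, then its Morley rank is at most $\alpha$.

\begin{lemma}\label{L:upper}
Let $A\leq B\leq M$ be small, with $\delta(B/A)\leq1$. Then every tuple of $B$ has Morley rank at most $\omega\cdot\delta(B/A)+\td(B/A)$ over $A$.
\end{lemma}
\begin{proof}
We use induction on the ordinal $\alpha=\omega\cdot\delta(B/A)+\td(B/A)$. Choose a basis $x$ as in Lemma \ref{L:kummer}, with locus $V$. By (\ref{E:basis}), $B=A\gen{x}$ and $\delta(V)=\delta(B/A)$. Take $O\subset V$ as in Lemma \ref{L:rotund}. It suffices to show that the set of green points of $O$ has rank at most $\alpha$.

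Let $A'\leq M$ be small and contain $A$, let $x'\in O$ be green, and put $B'=\cl(A'x')$. Then
\[\delta(B'/A')\leq\delta(A'\gen{x'}/A')\leq\delta(x'/A')\leq\delta(B/A).\]
If one of these inequalities is strict, $\Mr(x'/A')<\alpha$ by induction. Otherwise $B'=A'\gen{x'}$, and $x'$ spans $G(B')$ over $G(A')$. If $\td(x'/A')<\dim V$, induction again gives $\Mr(x'/A')<\alpha$. In the remaining case $x'$ is generic in $V$ over $A'$. By Lemma \ref{L:kummer} and Corollary \ref{C:backforth}, all such $x'$ have the same type over $A'$.
\end{proof}

\begin{corollary}\label{C:upper}
$\Mr(G)\leq\omega$ and $\Mr(K)\leq\omega\cdot2$. In particular, $T$ is $\omega$-stable.
\end{corollary}
\begin{proof}
Let $A\leq M$ be small, $a\in K$ and $d=\delta(\cl(Aa)/A)$. Then $d\leq2$, and $d\leq1$ if $a$ is green. By Lemma \ref{L:upper}, $\Mr(a/A)$ is finite if $d=0$, and less than $\omega\cdot2$ if $d=1$.

If $a$ is green and $d=1$, then $\cl(Aa)=A\gen{a}$ is as in Lemma \ref{L:minimal}(2). If $d=2$, then $\cl(Aa)=A\gen{a}$ is as in Lemma \ref{L:minimal}(3). In either case the type of $a$ over $A$ is uniquely determined, by Corollary \ref{C:backforth}.
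\end{proof}

\begin{proof}[Proof of the Main Theorem]
Since $\U\leq\Mr$, it remains to show that $\U(G)\geq\omega$ and $\U(K)\geq\omega\cdot2$.

By Axiom (II), the set $X=\{x\in G\mid x+1\in G\}$ is infinite. For $x\in X$ and any small $A$ we have $\delta(A\gen{x}/A)\leq0$, because $x$ and $x+1$ are multiplicatively independent over $A$ unless $x\in A$. By richness there are $c_1,\dotsc,c_n$ such that $k_0\gen{c}$ is self-sufficient and $\delta(k_0\gen{c})=2n$. We claim that the map
\[X^n\to K,\qquad x\mapsto c_1x_1+\dotsb+c_nx_n\]
is injective. If $x\neq x'$ had the same image, one of the $c_i$ would be algebraic over $x,x'$ and the other $c_j$. Then $\delta(k_0\gen{x,x',c})\leq2(n-1)$, which contradicts self-sufficiency. Hence $\U(K)\geq n$ for every $n$.

For $a\neq0$, the line $x_1+x_2=a$ is rotund, so $a$ is a sum of two green elements. Therefore $\U(G)$ cannot be finite, and $\U(G)\geq\omega$.

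Finally, let $g_1,g_2$ be independent generic elements of $G$, and put $a=g_1+g_2$ and $A=\cl(a)$. Every $g$ in the $a$-definable set $Y=\{g\in G\mid a-g\in G\}$ satisfies $\delta(A\gen{g}/A)\leq0$. So $Y$ has finite Morley rank by Lemma \ref{L:upper}, and $\U(g_1/a)$ is finite. The Lascar inequalities give
\[\omega\cdot2\leq\U(g_1,g_2)\leq\U(g_1/a)\oplus\U(a).\]
As $\omega\cdot2$ is a limit ordinal, $\U(a)\geq\omega\cdot2$.
\end{proof}

\begin{remark}
The proof shows that the Lascar ranks of $K$ and $G$ are also $\omega\cdot2$ and $\omega$. The set $X$ illustrates why the collapse of \cite{BHMW09} has no counterpart here. It is stable under Frobenius, and its elements are transcendental, so the equation $x_2=x_1+1$ has infinitely many green solutions as soon as it has one.
\end{remark}

\end{document}
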